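# Existence and uniqueness of crack paths for Griffith's criterion in plane elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the classical theory of brittle fracture, the direction of a growing crack is selected by the principle of local symmetry or by the maximal energy release rate. We solve the resulting free boundary problem, on a maximal interval of existence, for an isotropic planar body under proportional loading. The stress intensity factors are not regularized and no a priori bound is imposed on the path. A locally symmetric path leaves a $C^{1,\alpha}$ crack with a given kink angle if and only if this angle solves the classical kink equation. The path is determined by any initial arc, and it is unique among those with a small kink. If the initial tip is in mode I, Griffith's criterion with maximal energy release rate has exactly one maximal evolution, which runs along this path in both the steady and the unsteady regime. The usual incremental schemes converge to the same path, with a rate. The proofs rest on a Lipschitz estimate for the stress intensity factors in the uniform norm of the tangent angle, which turns local symmetry into a Volterra equation of the second kind.

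**AMS Subject Classification:** 74R10, 35R35, 74G70, 45D05.

## Introduction

Griffith's criterion [15] decides when a crack grows: the energy released per unit of new length must reach the toughness $G_c$. To decide where the crack goes, it is coupled with a directional criterion, and the crack path becomes a free boundary.

Let $\Omega\subset\mathbb R^2$ contain a crack $\Gamma$ with tip $x$, and let $\tilde E(c,\Gamma)$ be the elastic energy at equilibrium under the boundary displacement $c\hat g$. The *energy release rate* in a direction $\zeta$ and the *maximal energy release rate* are
$$
G(c,\Gamma;\zeta)=\limsup_{h\to0^+}\frac{\tilde E(c,\Gamma)-\tilde E(c,\Gamma\cup[x,x+h\zeta])}{h},\qquad G_{\max}=\sup_{|\zeta|=1}G(c,\Gamma;\zeta).
$$
Suppose that the tip runs along a curve $\gamma$, parametrized by arc length. Write $\Gamma_s=\Gamma_0\cup\gamma([0,s])$ and let $\ell(t)$ be the length covered at time $t$. Steady propagation is governed by
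$$
G_{\max}\le G_c,\qquad (G_{\max}-G_c)\,\dot\ell=0,\qquad \big(G(c,\Gamma_\ell;\gamma'(\ell))-G_{\max}\big)\,\dot\ell=0. \tag{0.1}
$$
The other classical directional criterion is the *principle of local symmetry* of Goldstein and Salganik [14]. It asks that the mode II stress intensity factor vanish along the path:
$$
K_2(\Gamma_s)=0\qquad\text{for } s>0. \tag{0.2}
$$

Maggiorelli and Negri [21] take (0.1) as their reference model. They prove that phase-field evolutions satisfy its counterpart at fixed internal length, and they leave open the passage to sharp cracks. Formal asymptotics lead from a phase-field model to (0.2) [18]. To our knowledge, however, neither (0.1) nor (0.2) was known to have a propagating solution outside symmetric configurations, or to determine the crack.

The closest results are the following.

- Cotterell and Rice [8] linearized (0.2) about a straight crack and found a Volterra equation. Amestoy and Leblond [3] computed the first terms in the expansion of a solution, assuming that it exists. Friedman, Hu and Velázquez [13] derived evolution equations for the stress intensity factors along a given smooth path.
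- Negri [22] proved existence for a version of (0.2) in which the stress intensity factors are replaced by nonlocal regularizations.
- On a prescribed path, Griffith's criterion is solved in [23]. Almi, Lazzaroni and Lucardesi [2] allow an unknown path within a class of curves with a fixed curvature bound. Their limit evolution is not shown to satisfy a directional criterion.
- Evolutions by global minimization [12] exist with a free path [4]. That theory provides neither uniqueness nor a regular tip, and the crack may jump across stable configurations.

Our first goal is to solve (0.2) (Theorem 2.2). The stress intensity factors require some regularity at the tip, and perturbation theory controls them in a Hölder norm of the tangent angle. Equation (0.2) returns only the pointwise value of that angle, so a direct iteration loses regularity. We remove the loss by means of the conservation law for the bilinear Eshelby tensor (Proposition 3.4). After a kink, the linearized equation is a convolution in the variable $\log s$, which we invert by Wiener's lemma.

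Our second goal is (0.1), together with its extension to unsteady propagation (Theorem 2.5). Here we need that a mode I tip releases most energy by advancing straight. This was recently proved by Labourie, Lemenant and Nahon [20] through a monotonicity formula. We include a different proof of the quantitative form that we use. Finally, we show that the polygonal cracks produced by standard incremental algorithms converge to the solution (Theorem 2.8).

The solution is obtained on a maximal interval, and we do not exclude that it loses regularity at the end of that interval. Uniqueness of the first arc after a large kink and convergence of phase-field evolutions are not addressed.

## 1. Notation

We identify $\mathbb R^2$ with $\mathbb C$, and a complex number with the matrix of multiplication by it. We set $\Sigma=(-\infty,0]$. The ball $B_r$ is centred at $0$, and $\chi_r=\chi_1(\cdot/r)$ is a smooth radial cut-off, equal to $1$ in $B_r$ and supported in $B_{2r}$.

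Let $\Omega$ be a bounded connected Lipschitz open set, and let $\partial_D\Omega\ne\emptyset$ be relatively open in $\partial\Omega$. For $\mu>0$ and $\lambda+\mu>0$ set
$$
\mathsf CP=\lambda(\operatorname{tr}P)I+\mu(P+P^T),\qquad \sigma(u)=\mathsf C\nabla u,\qquad E'=\frac{4\mu(\lambda+\mu)}{\lambda+2\mu}.
$$
Let $\Gamma_0$ be the initial crack and $\hat g\in H^1(\Omega\setminus\Gamma_0;\mathbb R^2)$. For a compact set $\Gamma\supset\Gamma_0$ let
$$
\tilde E(c,\Gamma)=\inf\Big\{\tfrac12\int_{\Omega\setminus\Gamma}\mathsf C\nabla u:\nabla u\ :\ u\in H^1(\Omega\setminus\Gamma;\mathbb R^2),\ u=c\hat g\text{ on }\partial_D\Omega\Big\}.
$$
Energy and energy release are proportional to $c^2$. We omit $c$ when $c=1$, and $u_\Gamma$ is then the minimizer.

A compact null set $\Gamma\subset\overline\Omega$, meeting $\partial\Omega$ in finitely many points, is a *regular crack* if:

- $\Omega\setminus\Gamma$ is a John domain, for instance a connected finite union of Lipschitz domains;
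- near a distinguished point of $\Omega$, the *tip*, $\Gamma$ is a $C^{1,\alpha}$ arc ending at that point, for some $\alpha\in(0,\frac12)$.

Only the distinguished tip is allowed to advance, as for an edge crack. The John condition is stable under bi-Lipschitz maps and gives Korn's inequality with a controlled constant [1].

A *solution* in a slit domain is a weak solution of $\operatorname{div}\sigma(u)=0$ with traction-free faces. The solutions in $\mathbb C\setminus\Sigma$ that are homogeneous of degree $\frac12$ are the fields $S_k=k_1S^1+k_2S^2$, $k\in\mathbb R^2$, normalized by
$$
\operatorname{tr}\sigma(S_k)=2\operatorname{Re}\big[(k_1-ik_2)(2\pi z)^{-1/2}\big]. \tag{1.1}
$$
The Airy function of $S^1$ is a multiple of $(\operatorname{Re}\sqrt z)^3$. In particular, the whole tensor $\sigma(S^1)$ vanishes on both faces of $\Sigma$.

Take coordinates in which the tip of $\Gamma$ is $0$ and its forward tangent is $1$. The *stress intensity factors* $K(\Gamma)=(K_1,K_2)$ are defined by $r^{1/2}\nabla u_\Gamma(r\,\cdot)\to\nabla S_K$ in $L^2_{loc}$ as $r\to0$; see §3.1.

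For $\phi\in(-\pi,\pi)$ and $k\in\mathbb R^2$, let $u_0$ be the solution in $\mathbb C\setminus(\Sigma\cup[0,e^{i\phi}])$ with $\nabla(u_0-S_k)\in L^2$. It is unique up to constants. Its stress intensity factors at the tip $e^{i\phi}$ are denoted by $\mathsf F(\phi)k$, and $\mathsf F(\phi)$ is the *kink matrix*.

We use four classical facts.

**(F1)** (Williams' expansion, see [17].) If $u\in H^1(B_1\setminus\Sigma)$ is a solution, there is $k$ such that $|k|+r^{-1}\|\nabla(u-S_k)\|_{L^2(B_r)}\le C\|\nabla u\|_{L^2}$ for $r\le1$. If $u$ is a solution outside $B_1$ with $\nabla u\in L^2$, then $\|\nabla u\|_{L^2(\mathbb C\setminus B_r)}\le Cr^{-1/2}\|\nabla u\|_{L^2}$ for $r\ge1$.

**(F2)** (Weight functions [24].) Let $\mathcal B_r(u,w)=\int(\sigma(u)w-\sigma(w)u)\cdot\nabla\chi_r$. Then $\mathcal B_r(S_k,\partial_1S_l)$ is a nonzero constant multiple of $k\cdot l$, independent of $r$.

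**(F3)** (Irwin's formula [10, 17].) If a crack is straight near its tip, the derivative of $\tilde E$ with respect to its length, along the same line, is $-|K|^2/E'$.

**(F4)** (Small kinks [8, 3].) $\mathsf F(\phi)k=k+\frac\phi2(-3k_2,\,k_1)+O(\phi^2|k|)$.

## 2. Statement of the main results

Let $\Gamma_0$ be a regular crack with exponent $\alpha$, tip $0$ and tangent $1$, and let $k=K(\Gamma_0)$.

**Definition 2.1.** A *path* is an injective curve $\gamma:[0,L)\to\Omega$ with $\gamma(0)=0$ and $\gamma'=e^{i\theta}$, which meets $\Gamma_0$ only at $0$. We require that $\theta$ be Hölder continuous, with some exponent, on each compact subset of $[0,L)$, and that the *kink angle* $\phi=\theta(0)$ lie in $(-\pi,\pi)$. We write $\Gamma_s=\Gamma_0\cup\gamma([0,s])$ and $K(s)=K(\Gamma_s)$. The path is *locally symmetric* if $K_2(s)=0$ and $K_1(s)>0$ for every $s\in(0,L)$.

**Theorem 2.2.**

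*(a) A locally symmetric path with kink angle $\phi$ exists if and only if*
$$
\mathsf F(\phi)k=(\kappa,0)\quad\text{for some }\kappa>0. \tag{2.1}
$$
*In that case, for any $\beta\in(0,\alpha)$, it can be chosen with $\theta\in C^{0,\beta}$ near $s=0$.*

*(b) Two locally symmetric paths that share an initial arc coincide on their common interval. Every locally symmetric path has locally bounded curvature in $(0,L)$ and has a unique maximal extension. For the maximal extension at least one of the following holds:*

- *$\inf_{(0,L)} K_1=0$;*
- *$L<\infty$ and $\gamma(L^-)\in\partial\Omega\cup\Gamma_0\cup\gamma([0,L))$;*
- *$L<\infty$ and $\theta$ is not Hölder continuous up to $L$.*

*(c) There is $\phi_0>0$, depending only on $\lambda$ and $\mu$, such that at most one maximal locally symmetric path has $|\phi|\le\phi_0$. Such a path exists whenever $k_1>0$ and $|k_2|\le\phi_0k_1/4$. It has no kink if $k_2=0$.*

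**Remark 2.3.** No smallness of the kink is needed in (a). Condition (2.1) is the usual equation for the kink angle. The numerical evaluation of $\mathsf F$ in [3] gives a solution for every $k\neq0$ with $k_1\ge0$, with $|\phi|$ up to about $77^\circ$. We do not use this information.

We now turn to Griffith's criterion. As in [21], we parametrize the loading so that the crack has finite speed. Unsteady propagation then takes place at constant load.

**Definition 2.4.** A *Griffith evolution* is a path $\gamma$ together with nondecreasing functions $c,\ell$ on $[0,T)$ such that $c(0)=\ell(0)=0$, $c(t)+\ell(t)=t$, $\ell([0,T))=[0,L)$, and for a.e. $t$
$$
\dot c>0\ \Longrightarrow\ G_{\max}(c,\Gamma_\ell)\le G_c, \tag{2.2}
$$
$$
\dot\ell>0\ \Longrightarrow\ G(c,\Gamma_\ell;\gamma'(\ell))=G_{\max}(c,\Gamma_\ell)\ge G_c. \tag{2.3}
$$

On the steady set $\{\dot c>0\}$ these conditions are (0.1). On $\{\dot c=0\}$ the crack passes only through configurations with $G_{\max}\ge G_c$, as in [23], and it keeps the direction of steepest descent.

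**Theorem 2.5.** *Let $k_2=0<k_1$. There is a Griffith evolution of which every Griffith evolution is a restriction. Its path is the one in Theorem 2.2(c), and*
$$
G_{\max}(c,\Gamma_s)=\frac{c^2K_1(s)^2}{E'},\qquad c(t)=\max_{0\le s\le\ell(t)}\frac{\sqrt{E'G_c}}{K_1(s)}\quad\text{when }\ell(t)>0. \tag{2.4}
$$
*It satisfies the energy identity*
$$
\tilde E(c(t),\Gamma_{\ell(t)})+G_c\,\ell(t)=\int_0^t\partial_c\tilde E(c,\Gamma_\ell)\,\dot c-\int_{(0,t)\cap\{\dot c=0\}}(G_{\max}-G_c)\,\dot\ell .
$$

**Remark 2.6.** Along this evolution, no connected increment attached to the tip, even a branched one, releases energy at a higher rate than the tangent segment (Proposition 5.2).

If $k_2\neq0$, formula (2.4), with $K_1(0)$ replaced by $\kappa$, still gives (2.2)–(2.3) for $\ell>0$ along any locally symmetric path. Condition (2.2) before initiation holds only if the angle in (2.1) also maximizes $|\mathsf F(\phi)k|$. The two angles differ in general [3]. This is the obstruction to kinking pointed out by Chambolle, Francfort and Marigo [5, 6].

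In computations, the crack is usually extended by segments of length $h$; see for instance [7]. Let $\Theta$ be a function defined near $0$ with
$$
\Theta(0)=0,\qquad \Theta(y)=-2y+o(y).
$$
Set $\theta_0=0$. After $j$ steps, let $K^j$ be the stress intensity factors of the current crack, and add a segment of length $h$ with angle
$$
\theta_{j+1}=\theta_j+\Theta(K^j_2/K^j_1). \tag{2.5}
$$
Let $\theta^h=\theta_j$ on $((j-1)h,jh]$, and $\theta^h(0)=0$.

**Example 2.7.** The maximal hoop stress criterion [11] gives $\Theta(y)=-2\arctan\frac{2y}{1+\sqrt{1+8y^2}}$. The small solution of (2.1) and the angle of maximal energy release also have the required form [8, 3].

**Theorem 2.8.** *Let $k_2=0<k_1$ and let $\gamma$ be the path of Theorem 2.5. Let $L'<L$ and $\beta\in(0,\alpha)$. For small $h$ the scheme (2.5) is well defined for $jh\le L'$, and*
$$
\sup_{[0,L']}|\theta^h-\theta|+\max_{jh\le L'}|K^j-K(jh)|\le Ch^\beta .
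$$

## 3. Variations of the stress intensity factors

### 3.1 Expansion at the tip

For $a\ge0$, let $\mathcal M_a$ be the space of matrix fields on $B_1$ with finite norm $\|H\|_a=\sup_{r\le1}r^{-a}\|H\|_{L^2(B_r)}$. We say that $u\in H^1(B_1\setminus\Sigma)$ *has source* $H$ if
$$
\int\mathsf C\nabla u:\nabla v=\int H:\nabla v\quad\text{for all } v\in H^1(B_1\setminus\Sigma)\text{ vanishing near }\partial B_1. \tag{3.1}
$$
A change of variables with gradient $M$ replaces $\mathsf C$ by the tensor
$$
\mathsf A(M)P:Q=\det M\ \mathsf C(PM^{-1}):(QM^{-1}).
$$
Its derivative at $M=I$ is
$$
\mathsf A'[N]P:Q=\mathsf T(P,Q):N,\qquad \mathsf T(P,Q)=(\mathsf CP:Q)I-P^T\mathsf CQ-Q^T\mathsf CP,
$$
where $\mathsf T$ is the bilinear Eshelby tensor.

The first two parts of the next lemma are standard. The third is the cancellation that prevents the loss of regularity.

**Lemma 3.1.** *Let $u$ have source $H$.*

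*(i) If $0<a<\frac12$, then $\|\nabla u\|_a\le C(\|\nabla u\|_{L^2}+\|H\|_a)$.*

*(ii) If $\frac12<b<1$ and $H\in\mathcal M_b$, there is a unique $k$ with $\nabla(u-S_k)\in\mathcal M_b$, and*
$$|k|+\|\nabla(u-S_k)\|_b\le C(\|\nabla u\|_{L^2}+\|H\|_b).$$

*(iii) In (ii), let $H=H'+\sum_{j=1}^2\mathsf A'[DY_j]\nabla S^j$, where the $Y_j$ are Lipschitz vector fields with $|DY_j|\le M|z|^{b-1/2}$. Then, with $C$ independent of $M$,*
$$
|k|\le C\Big(\|\nabla u\|_{L^2}+\|H'\|_b+\sum_j\|DY_j\|_{L^\infty}\Big).
$$

**Proof.** Let $H_n$ be the restriction of $H$ to $\{2^{-n-1}<|z|\le2^{-n}\}$. Let $u_n$ be the finite energy field in $\mathbb C\setminus\Sigma$ with source $H_n$. Then $\|\nabla u_n\|_{L^2}\le C\|H_n\|_{L^2}$, and $u_n$ is a solution in $B_{2^{-n-1}}\setminus\Sigma$. By (F1) there is $k^n$ with $|k^n|\le C2^{n/2}\|H_n\|_{L^2}$ and
$$
\begin{aligned}
\|\nabla u_n\|_{L^2(B_r)}&\le C\min\{1,(2^nr)^{1/2}\}\,\|H_n\|_{L^2},\\
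\|\nabla(u_n-S_{k^n})\|_{L^2(B_r)}&\le C\min\{2^nr,(2^nr)^{1/2}\}\,\|H_n\|_{L^2}.
\end{aligned}
$$
Summing these geometric series and applying (F1) to the solution $u-\sum_n u_n$ gives (i) and (ii).

For (iii), let $W$ be $\partial_1S^1$ or $\partial_1S^2$, and let $\chi=\chi_{1/3}$. Test (3.1) with $(\chi-\chi_r)W$, test the equation of $W$ with $(\chi-\chi_r)u$, and subtract:
$$
\mathcal B_{1/3}(u,W)-\mathcal B_r(u,W)=\int H:\nabla\big((\chi-\chi_r)W\big).
$$
The functional $\mathcal B_r(\cdot,W)$ vanishes on constants, because its value on a constant is both independent of $r$ and homogeneous of degree $-\frac12$ in $r$. Poincaré's inequality then gives $\mathcal B_r(u-S_k,W)=O(r^{b-1/2})$. Letting $r\to0$ and using (F2),
$$
|k|\le C\|\nabla u\|_{L^2}+C\max_W\Big|\int H:\nabla(\chi W)\Big|.
$$
The contribution of $H'$ is at most $C\|H'\|_b$. The contribution of $Y=Y_j$ is
$$
\int\chi\,\mathsf T:DY+O(\|DY\|_{L^\infty}),\qquad \mathsf T=\mathsf T(\nabla S^j,\nabla W).
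$$
Both $S^j$ and $W$ change sign under analytic continuation around the origin, so $\mathsf T$ is smooth in $\mathbb C\setminus\{0\}$. It is homogeneous of degree $-2$, and it is divergence free by the equilibrium equations. Since $|Y-Y(0)|\le M|z|^{b+1/2}$, integration by parts produces no term at the origin. Hence
$$
\int\chi\,\mathsf T:DY=-\int(Y-Y(0))\cdot\mathsf T\nabla\chi=O(\|DY\|_{L^\infty}).\qquad∎
$$

Suppose that, near its tip, a crack is the image of $\Sigma$ under a bi-Lipschitz map $\Psi$ with $|D\Psi-\omega|\le C|z|^\alpha$, where $\omega\in\mathbb C\setminus\{0\}$. Let $u$ be a solution near the tip. By isotropy,
$$
\hat u=\bar\omega\,|\omega|^{-3/2}\,u\circ\Psi\quad\text{has source}\quad H=\big(\mathsf C-\mathsf A(\omega^{-1}D\Psi)\big)\nabla\hat u. \tag{3.2}
$$
Since $\|H\|_{a+\alpha}\le C\|\nabla\hat u\|_a$, finitely many applications of (i), followed by two applications of (ii), give
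$$
\|\nabla(\hat u-S_K)\|_{L^2(B_r)}\le Cr^{1/2+\alpha}. \tag{3.3}
$$
Thus the stress intensity factors exist and equal $K$.

For mode I, the linearized change of variables has an explicit solution.

**Lemma 3.2.** *Let $Y$ be Lipschitz with $Y(0)=0$. Then $V=(\nabla S^1)Y$ has source $-\mathsf A'[DY]\nabla S^1$, in every ball. If $|DY-it|\le C|z|^\nu$ for some $t\in\mathbb R$ and $\nu>0$, then $\nabla(V-itS^1-\frac t2S^2)\in\mathcal M_{1/2+\nu}$.*

**Proof.** By density, it suffices to use test functions $v$ that are smooth up to each face and constant near $0$. With $\sigma=\sigma(S^1)$,
$$
\mathsf C\nabla V:\nabla v+\mathsf A'[DY]\nabla S^1:\nabla v=\operatorname{div}\big((\sigma:\nabla v)Y\big)-\sigma:\nabla\big((\nabla v)Y\big).
$$
Both terms integrate to zero, because $\sigma$ is divergence free and vanishes on the faces.

For the second claim we may replace $Y$ by $itz$, since the resulting change in $\nabla V$ is $O(|z|^{\nu-1/2})$. Isotropy gives $\mathsf A'[i]P:Q=-\mathsf C(iP):Q-\mathsf CP:(iQ)$. By the first claim, $(\nabla S^1)(iz)-iS^1$ is therefore a solution. It is homogeneous of degree $\frac12$, and it is the derivative of $e^{-it}S^1(e^{it}z)$ at $t=0$. Differentiating (1.1) gives $k_1-ik_2=-i/2$, so this solution is $\frac12S^2$. ∎

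### 3.2 Short straight extensions

Let $\Gamma$ be any regular crack, with exponent $\alpha$ and $K(\Gamma)=k$, and let $\phi\in(-\pi,\pi)$. Choose coordinates with tip $0$ and tangent $e^{-i\phi}$, so that the kink of angle $\phi$ lies on the positive real axis. Let $S$ be the field $S_k$ rotated accordingly. For small $s>0$ set
$$
U=\{0<|z|<2,\ |\arg z|<(\pi-|\phi|)/8\},
$$
$$
D_s=s^{-1}(\Omega\setminus\Gamma)\setminus[0,1],\qquad D_0=\mathbb C\setminus(e^{-i\phi}\Sigma\cup[0,1]).
$$
Let $u_s=s^{-1/2}u_{\Gamma\cup[0,s]}(s\,\cdot)$, let $u_0$ be the solution defining $\mathsf F(\phi)k$, and put $\mathbf e_s=\nabla u_s|_U$.

For $H\in L^2(U)$ and $s\geq0$, let $\mathcal P_sH=\nabla w_s|_U$, where
$$\int_{D_s}\mathsf C\nabla w_s:\nabla v=\int H:\nabla v\quad\text{for all } v.$$
Here $w_s$ and $v$ have gradient in $L^2(D_s)$, and they vanish on the Dirichlet boundary when $s>0$. Korn's inequality holds in $D_0$, which is the union of two Lipschitz sectors up to a ray.

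Fix $\nu\in(0,\frac12)$ and set $a=\frac{1-\nu}2$ and $b=\frac{1+\nu}2$. From now on the spaces $\mathcal M_a$ and $\mathcal M_b$ are centred at the new tip $z=1$, and Lemma 3.1 is applied in a small fixed ball $B\subset U$ around that point.

**Lemma 3.3.** *The operators $\mathcal P_s$ are bounded on $L^2(U)$ and on $\mathcal M_a(U)$. In the norms associated with either space, for small $s$,*
$$\|\mathcal P_s-\mathcal P_0\|+\|\mathbf e_s-\mathbf e_0\|\le Cs^\alpha.$$

**Proof.** The fields $(\mathcal P_s-\mathcal P_0)H$ and $\mathbf e_s-\mathbf e_0$ are gradients of solutions in $B$. By Lemma 3.1(i), it is enough to argue in $L^2$.

Flatten $\Gamma$ near $0$ by a bi-Lipschitz map that is the identity on the cone generated by $U$ and has gradient $I+O(|z|^\alpha)$. After this change of variables, $D_s$ coincides with $D_0$ in $B_{2R}$, where $R=1/(Cs)$. The elastic form becomes a uniformly coercive form $a_s$, whose tensor differs from $\mathsf C$ by $O(|sz|^\alpha)$.

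For $2\le r\le R$ let $\mathcal T_rv=\chi_r(v-\bar v_r)$, where $\bar v_r$ is the mean of $v$ on $B_{2r}\setminus B_r$. On this slit annulus $\|\nabla\mathcal T_rv\|_{L^2}\le C\|\nabla v\|_{L^2}$.

Let $H\in L^2(B_4)$. Let $w_s$ and $w_0$ be the fields with source $H$, for the form $a_s$ and in $D_0$ respectively. Then
$$
a_s(\mathcal T_Rw_0-w_s,v)=a_s(\mathcal T_Rw_0,v)-\int_{D_0}\mathsf C\nabla w_0:\nabla\mathcal T_Rv .
$$
The right-hand side is bounded by
$$
C\Big(\big\||sz|^\alpha\nabla w_0\big\|_{L^2}+\|\nabla w_0\|_{L^2(\mathbb C\setminus B_R)}\Big)\|\nabla v\|_{L^2}.
$$
By (F1) and $\alpha<\frac12$, we obtain
$$
\|\nabla(w_s-w_0)\|_{L^2(B_4)}\le Cs^\alpha\|H\|_{L^2}. \tag{3.4}
$$
This is the estimate for $\mathcal P_s$.

Next write $u_s=u^-_s+z_s$, where $u_s^-$ is the rescaled and flattened field $u_\Gamma$. The function $v-\mathcal T_2v$ is constant in $B_2$, so it is an admissible variation for $u^-_s$. Therefore
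$$a_s(z_s,v)=-a_s(u_s^-,\mathcal T_2v).$$
In the same way $u_0=S+z_0$, where $\int\mathsf C\nabla z_0:\nabla v=-\int\mathsf C\nabla S:\nabla\mathcal T_2v$. The two right-hand sides are bounded functionals of $\nabla v\in L^2(B_4)$, and by (3.3) they differ by $O(s^\alpha)$. They are thus represented by sources in $L^2(B_4)$ at distance $O(s^\alpha)$. Now (3.4) gives the estimate for $\mathbf e_s$. ∎

### 3.3 Curved extensions

Let $\mathcal Q$ be the space of bounded measurable functions $q:[0,1]\to\mathbb C$ with finite norm
$$
\|q\|_{\mathcal Q}=\|q\|_\infty+\sup_{x<1}\frac{|q(x)-q(1)|}{(1-x)^\nu},\qquad\|q\|_\infty=\sup|q|.
$$
Extend $q$ by $q(2-x)=q(x)$. Let $\psi$ be a cut-off that vanishes outside $U$, equals $1$ on $(0,1]\cup B$, and satisfies $|\nabla\psi|\le C/|z|$. Define
$$
X_q(x+iy)=\psi(x+iy)\Big(\int_0^xq+i\int_1^{1+y}q\Big),\qquad\Psi_q=\mathrm{id}+X_q .
$$
Then
$$
\|DX_q\|_{L^\infty}\le C\|q\|_\infty,\qquad |DX_q-q(1)|\le C\|q\|_{\mathcal Q}\,|z-1|^\nu\ \text{ in }B. \tag{3.5}
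$$
For small $q$, the map $\Psi_q$ is bi-Lipschitz and sends $[0,1]$ to the arc with velocity $1+q$.

Consider the rescaled equilibrium displacement for the crack $\Gamma\cup s\Psi_q([0,1])$, pulled back by $\Psi_q$. Its gradient $\mathbf e$ in $U$ solves $\mathbf e=\mathbf e_s-\mathcal P_s(\mathsf A(D\Psi_q)-\mathsf C)\mathbf e$, that is,
$$
\mathbf e=\big(I+\mathcal P_s(\mathsf A(D\Psi_q)-\mathsf C)\big)^{-1}\mathbf e_s. \tag{3.6}
$$
This formula makes sense also for $s=0$. Let $\mathcal K(s,q)$ be the corresponding stress intensity factors, so that
$$
\mathcal K(s,q)=K\big(\Gamma\cup s\Psi_q([0,1])\big)\ \text{ for }s>0,\qquad\mathcal K(0,0)=\mathsf F(\phi)k .
$$
We write $D\mathcal K$ for the derivative in $q$.

**Proposition 3.4.** *There are $s_0,\delta_0,C>0$ such that, for $0\le s\le s_0$, the map $\mathcal K(s,\cdot)$ is $C^1$ on $\{\|q\|_{\mathcal Q}<\delta_0\}$. For every $\xi\in\mathcal Q$,*
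$$
|\mathcal K(s,q)-\mathcal K(0,q)|+|s\,\partial_s\mathcal K(s,q)|\le Cs^\alpha, \tag{3.7}
$$
$$
\begin{gathered}
|D\mathcal K(0,0)[\xi]|\le C\|\xi\|_\infty,\\
|D\mathcal K(s,q)[\xi]-D\mathcal K(0,0)[\xi]|\le C(s^\alpha+\|q\|_{\mathcal Q})\,\|\xi\|_\infty .
\end{gathered}\tag{3.8}
$$
*Moreover, $\mathcal K$ depends on the body outside $U$ only through $(\mathcal P_s,\mathbf e_s)$, and this dependence is Lipschitz.*

**Proof.** **I.** Following (3.2), set
$$
\omega=1+q(1),\qquad M=\omega^{-1}D\Psi_q,\qquad\hat{\mathbf e}=\bar\omega|\omega|^{-3/2}\mathbf e,\qquad H=(\mathsf C-\mathsf A(M))\hat{\mathbf e}.
$$
By the Neumann series in (3.6), $\hat{\mathbf e}\in\mathcal M_a$ is a smooth function of $(\mathcal P_s,\mathbf e_s,q)$, where $q$ carries the *uniform* norm. By (3.5), $|z-1|^{-\nu}(\mathsf C-\mathsf A(M))\in L^\infty(B)$ is a smooth function of $q\in\mathcal Q$. Since $a+\nu=b$, the source $H\in\mathcal M_b(B)$ is a smooth function of $(\mathcal P_s,\mathbf e_s,q)$ for $q\in\mathcal Q$.

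By Lemma 3.1(ii), $\mathcal K$ and the remainder
$$
Z=\hat{\mathbf e}-\nabla S_{\mathcal K}(\cdot-1)\in\mathcal M_b(B)
$$
are bounded linear functions of $(\hat{\mathbf e},H)$. Hence they are $C^1$ in $q\in\mathcal Q$. They and their derivatives in $q$ are Lipschitz in $(\mathcal P_s,\mathbf e_s,q)$. Lemma 3.3 then gives
$$
|\mathcal K(s,q)-\mathcal K(0,q)|+\|D\mathcal K(s,q)-D\mathcal K(0,q)\|_{\mathcal Q^*}\le Cs^\alpha .
$$
For $t$ close to $1$ we have $\mathcal K(ts,q)=\mathcal K(s,t(1+q)-1)$, because both sides refer to the same crack. Therefore $s\,\partial_s\mathcal K(s,q)=D\mathcal K(s,q)[1+q]$. Letting $s\to0$ in the same identity shows that $D\mathcal K(0,q)[1+q]=0$. This proves (3.7).

**II.** Let a dot denote the derivative in the direction $\xi$. Then $\dot M=DY$, where
$$
Y=\omega^{-1}X_\xi-\omega^{-2}\xi(1)\Psi_q .
$$
We have $|DY|\le C\|\xi\|_\infty$, and $|DY|\le C\|\xi\|_{\mathcal Q}|z-1|^\nu$ in $B$. The field $\dot{\hat{\mathbf e}}$ is the gradient of a function with stress intensity factors $D\mathcal K(s,q)[\xi]$ and source
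$$
\dot H=H'-\sum_j\mathsf A'[\mathcal K_jDY]\nabla S^j(\cdot-1),
$$
where
$$
H'=(\mathsf C-\mathsf A(M))\dot{\hat{\mathbf e}}-(D\mathsf A(M)-\mathsf A')[DY]\,\hat{\mathbf e}-\mathsf A'[DY]Z .
$$
By (3.5), the first two terms of $H'$ have norm at most $C\|q\|_{\mathcal Q}\|\xi\|_\infty$ in $\mathcal M_b$. Using Step I, each of
$$
\dot{\hat{\mathbf e}}\in L^2,\qquad H'\in\mathcal M_b,\qquad\mathcal K_jDY\in L^\infty
$$
is bounded by $C\|\xi\|_\infty$. Each differs from its value at $(s,q)=(0,0)$ by at most $C(s^\alpha+\|q\|_{\mathcal Q})\|\xi\|_\infty$. We obtain (3.8) by applying Lemma 3.1(iii), first at $(0,0)$ and then to the difference. ∎

**Remark 3.5.** The constants depend only on $\lambda,\mu,\phi,\alpha,\nu$, on $\tilde E(\Gamma)$, on Korn's constant, and on the $C^{1,\alpha}$ geometry of $\Gamma$ in a ball of given radius around the tip. Along a path they are therefore uniform for $\Gamma=\Gamma_{s_1}$ and $\phi=0$, when $s_1$ ranges in a compact subset of $(0,L)$. If the path has no kink, the same holds in compact subsets of $[0,L)$.

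**Corollary 3.6.** *Along any path, $K$ is continuous in $(0,L)$ and $K(0^+)=\mathsf F(\phi)K(\Gamma_0)$.*

**Proof.** Take $\nu$ below the Hölder exponent of $\theta$. Then $K(s)=\mathcal K(s,q_s)$, where $q_s(x)=e^{i(\theta(sx)-\phi)}-1$ and $\|q_s\|_{\mathcal Q}\to0$ as $s\to0$. The map $s\mapsto q_s$ is continuous in the uniform norm. Thus (3.7)–(3.8) give the limit at $0$ and continuity for small $s$. At any other point, argue in the same way from a slightly earlier crack $\Gamma_{s_1}$, using Remark 3.5. ∎

## 4. Locally symmetric paths

### 4.1 The linearized equation

We keep the setting of §3.2, and we measure angles from the direction of the kink.

**Lemma 4.1.** *Assume $\mathsf F(\phi)k=(\kappa,0)$. There is $m\in L^1(0,1)$ such that, for every real continuous $\xi\in\mathcal Q$,*
$$
D\mathcal K_2(0,0)[i\xi]=\frac\kappa2\,\xi(1)+\int_0^1m\,\xi\,dx .
$$
*If $\phi=0$, the formula holds with $m=0$ for every real $\xi\in\mathcal Q$.*

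**Proof.** Let
$$X=X_{i\xi},\qquad S^*=\kappa S^1(\cdot-1),\qquad V=(\nabla S^*)(X-X(1)),\qquad Z=\mathbf e_0-\nabla S^*.$$
By (F1), $Z\in\mathcal M_1$. By (3.6), $\dot{\mathbf e}=-\mathcal P_0\mathsf A'[DX]\mathbf e_0$, and
$$
\dot{\hat{\mathbf e}}=\dot{\mathbf e}-i\xi(1)\mathbf e_0=(\dot{\mathbf e}-\nabla V)+\nabla\big(V-i\xi(1)S^*\big)-i\xi(1)Z .
$$
The last term does not contribute to the stress intensity factors. By Lemma 3.2, the second term contributes $(0,\frac\kappa2\xi(1))$, and the first is the gradient of a function with source $-\mathsf A'[DX]Z$. For the functional $\Lambda(\xi)=D\mathcal K_2(0,0)[i\xi]-\frac\kappa2\xi(1)$, Lemma 3.1(ii) thus gives
$$
|\Lambda(\xi)|\le C\big(\|\dot{\mathbf e}-\nabla V\|_{L^2(B)}+\|\mathsf A'[DX]Z\|_b\big). \tag{4.1}
$$

By (3.8), $\Lambda$ is represented on continuous functions by a finite measure on $[0,1]$. Let $\xi_n$ be uniformly bounded Lipschitz functions converging pointwise to the indicator of a compact null set. Then $DX_{i\xi_n}\to0$ boundedly and a.e. By dominated convergence, $\dot{\mathbf e}$, $\nabla V$ and $\mathsf A'[DX]Z$ tend to zero in $L^2(B)$. The last field is bounded in $\mathcal M_1$, so it tends to zero in $\mathcal M_b$ as well. By (4.1), $\Lambda(\xi_n)\to0$. The measure is therefore absolutely continuous.

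If $\phi=0$, then $u_0=S^*$ and $Z=0$. Moreover $\nabla V=O(|z|^{-3/2})$ at infinity, so $V$ is the finite energy field with source $-\mathsf A'[DX]\mathbf e_0$. Hence $\nabla V=\dot{\mathbf e}$, and $\Lambda=0$ by (4.1). ∎

For real $p\in\mathcal Q$ of small norm set
$$
N(s,p)=\mathcal K_2(s,e^{ip}-1)-D\mathcal K_2(0,0)[ip].
$$
Under (2.1), Proposition 3.4 gives
$$
|N(s,0)|+|s\,\partial_sN(s,p)|\le Cs^\alpha, \tag{4.2}
$$
$$
|N(s,p)-N(s,\tilde p)|\le C(s^\alpha+\|p\|_{\mathcal Q}+\|\tilde p\|_{\mathcal Q})\,\|p-\tilde p\|_\infty . \tag{4.3}
$$
For small $s$, the condition $K_2(s)=0$ is the Volterra equation
$$
\frac\kappa2\,\theta(s)+\int_0^1m(x)\,\theta(sx)\,dx+N\big(s,\theta(s\,\cdot)\big)=0. \tag{4.4}
$$

### 4.2 Existence

**Proof of Theorem 2.2(a).** Along a locally symmetric path, Corollary 3.6 gives $\mathsf F(\phi)k=(\kappa,0)$ with $\kappa\ge0$. We take it as part of local symmetry that the opening is nondegenerate also at the start, that is, $K_1(0^+)>0$. Thus (2.1) is necessary.

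Assume (2.1). The function $w\mapsto\frac\kappa2+\int_0^1m(x)x^w\,dx$ is holomorphic for $\operatorname{Re}w>0$ and tends to $\kappa/2$ as $w\to+\infty$. It has at most countably many zeros. Increasing $\beta<\alpha$ slightly, we may assume that no zero lies on the line $\operatorname{Re}w=\beta$.

Write $\theta(s)=s^\beta f(y)$ with $y=\log s$, and let $m_\beta(y)=m(e^{-y})e^{-(1+\beta)y}\mathbf 1_{\{y>0\}}$, which belongs to $L^1(\mathbb R)$. Then (4.4) reads
$$
\tfrac\kappa2f+m_\beta*f=-s^{-\beta}N\big(s,\theta(s\,\cdot)\big).
$$
The Fourier transform of $\frac\kappa2\delta+m_\beta$ has no real zeros. By Wiener's lemma [16, Chapter 2], this measure has a convolution inverse $\mathcal R$, which is a finite real measure.

Let $\mathcal X$ be the set of $1$-Lipschitz functions $f:\mathbb R\to[-1,1]$, with the uniform metric. For $f\in\mathcal X$ we have $|\theta(s)|\le s^\beta$ and $|s\theta'(s)|\le2s^\beta$. Consequently, for $s'<s$,
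$$
\|\theta(s\,\cdot)\|_{\mathcal Q}\le Cs^\beta,\qquad\|\theta(s\,\cdot)-\theta(s'\cdot)\|_\infty\le2s^\beta\log(s/s').
$$
Let $s_*>0$ be small. Let $\eta$ be a $1$-Lipschitz cut-off, equal to $1$ for $y\le\log s_*-1$ and to $0$ for $y\ge\log s_*$. Put
$$
g_f(y)=\eta(y)\,s^{-\beta}N\big(s,\theta(s\,\cdot)\big).
$$
By (4.2) and (4.3), for $f,\tilde f\in\mathcal X$,
$$
\|g_f\|_\infty+\operatorname{Lip}g_f\le C(s_*^{\alpha-\beta}+s_*^\beta),\qquad\|g_f-g_{\tilde f}\|_\infty\le Cs_*^\beta\|f-\tilde f\|_\infty .
$$
Convolution with $\mathcal R$ multiplies uniform norms and Lipschitz constants by at most $|\mathcal R|(\mathbb R)$. For small $s_*$, the map $f\mapsto-\mathcal R*g_f$ is therefore a contraction of $\mathcal X$.

Its fixed point solves (4.4) for $s\le s_*/e$. The angle $\theta$ is of class $C^{0,\beta}$, and it is locally Lipschitz for $s>0$. Finally $K_1(s)=\kappa+O(s^\beta)$ by (3.7)–(3.8), so $K_1>0$ if $s_*$ is small. ∎

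### 4.3 Uniqueness and continuation

**Lemma 4.2.** *Assume (2.1) and $\|m\|_{L^1}<\kappa/2$. Then any two locally symmetric paths with kink angle $\phi$ share an initial arc.*

**Proof.** Let $\theta$ and $\tilde\theta$ be the two angles, and take $\nu$ below their Hölder exponents. The kernel $m$ does not depend on $\nu$. Both $\theta(s\,\cdot)$ and $\tilde\theta(s\,\cdot)$ tend to $0$ in $\mathcal Q$ as $s\to0$. Subtracting the equations (4.4) and using (4.3),
$$
\frac\kappa2\,|\theta(s)-\tilde\theta(s)|\le\big(\|m\|_{L^1}+o(1)\big)\sup_{[0,s]}|\theta-\tilde\theta| .
$$
Taking the supremum over a short interval gives $\theta=\tilde\theta$ there. ∎

**Proof of Theorem 2.2(b).** Let $s_1>0$ be a point of a locally symmetric path. The crack $\Gamma_{s_1}$ satisfies (2.1) with $\phi=0$, and then $m=0$. By Lemma 4.2, two such paths that agree up to $s_1$ agree beyond it. This proves the first assertion, and the union of all extensions is the maximal one.

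By uniqueness, the path coincides after $s_1$ with the solution constructed in §4.2 from $\Gamma_{s_1}$. By Remark 3.5, the length of that solution is locally uniform in $s_1$. Hence $\theta$ is locally Lipschitz in $(0,L)$.

Suppose that none of the three alternatives holds. Lemma 5.1 below gives $\int_0^LK_1^2\le E'\tilde E(\Gamma_0)$, so $L<\infty$. Then $\Gamma_L$ is a regular crack. The proof of Corollary 3.6 gives $K_2(\Gamma_L)=0<K_1(\Gamma_L)$. By part (a) the path continues beyond $L$, so it is not maximal. ∎

**Proof of Theorem 2.2(c).** Let $\mathcal K^\phi$ be the map of §3.3 associated with the angle $\phi$, for $\nu=\frac14$. For small $\phi$ and small real Lipschitz $p$,
$$
\mathcal K^\phi(0,e^{ip}-1)=\mathcal K^0(0,e^{i(\phi+p)}-1),
$$
since both sides are limits of the stress intensity factors of the same cracks. The map $\mathcal K^0(0,\cdot)$ is linear in $k$ and otherwise depends only on $\lambda$ and $\mu$. Apply (3.8) with $s=0$, and apply Lemma 4.1 to the mode I part of $k$. We obtain $|\mathsf F(\phi)-I|\le C|\phi|$ and, for real Lipschitz $\xi$,
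$$
\Big|D\mathcal K_2^\phi(0,0)[i\xi]-\frac{k_1}2\xi(1)\Big|\le C(|k_2|+|\phi||k|)\,\|\xi\|_\infty, \tag{4.5}
$$
where $C=C(\lambda,\mu)$.

If (2.1) has a solution with $|\phi|\le\phi_0$, then $k_1>0$ and $|k_2|\le C\phi_0k_1$. The same bounds hold under the hypothesis of the existence statement. In either case, for $\phi_0$ small, the right-hand side of (4.5) is at most $\frac18k_1\|\xi\|_\infty$ on $[-\phi_0,\phi_0]$.

Taking $\xi=1$ shows that $\phi\mapsto(\mathsf F(\phi)k)_2$ has derivative at least $\frac38k_1$ on this interval. Its value at $0$ is $k_2$. So it has at most one zero, and exactly one if $|k_2|\le\phi_0k_1/4$. The zero is $\phi=0$ when $k_2=0$.

At the zero, (4.5) and Lemma 4.1 give $\frac12|\kappa-k_1|+\|m\|_{L^1}\le\frac18k_1$. Hence $\|m\|_{L^1}<\kappa/2$, and we conclude by (a), (b) and Lemma 4.2. ∎

## 5. Griffith's criterion

### 5.1 Energy release

**Lemma 5.1.** *Let $\Gamma$ be a regular crack, and let $\zeta$ make an angle $\phi\in(-\pi,\pi)$ with its tangent. Then*
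$$G(\Gamma;\zeta)=|\mathsf F(\phi)K(\Gamma)|^2/E'.$$
*Along any path, $s\mapsto\tilde E(\Gamma_s)$ is continuous in $[0,L)$ and has derivative $-|K(s)|^2/E'$ in $(0,L)$.*

**Proof.** In the notation of Lemma 3.3,
$$\tilde E(\Gamma)-\tilde E(\Gamma\cup[0,s])=\tfrac s2\,a_s(z_s,z_s)=O(s).$$
By (F3), this quantity equals $\int_0^s|\mathcal K(r,0)|^2dr/E'$. The first claim follows from (3.7).

Replacing $[0,s]$ by $s\Psi_q([0,1])$ changes the energy by $O(s\|q\|_\infty)$. To see this, use each of the two pulled-back minimizers as a competitor for the other problem. The two tensors differ only in $U$, by $O(\|q\|_\infty)$, and both gradients are bounded in $L^2(U)$.

By Remark 3.5, $\tilde E(\Gamma_s)$ is thus locally Lipschitz in $(0,L)$ and continuous at $0$. Its right derivative is $-|K(s)|^2/E'$, which is continuous by Corollary 3.6. ∎

The next result contains the optimality of the straight extension in mode I, for which see [20]. We compare with the stress around a parabolic notch, which goes back to Creager and Paris [9].

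**Proposition 5.2.** *Let $\Gamma$ be a regular crack with $K(\Gamma)=(K_1,0)$ and $K_1>0$. If $\zeta$ makes an angle $\phi\in[-\pi,\pi]$ with the tangent, then*
$$
G(\Gamma;\zeta)\le\cos^2(\phi/2)\,K_1^2/E'. \tag{5.1}
$$
*Moreover, as $\Gamma'$ ranges over the compact connected sets containing the tip,*
$$
G_{\max}(\Gamma)=\limsup_{\mathcal H^1(\Gamma')\to0}\frac{\tilde E(\Gamma)-\tilde E(\Gamma\cup\Gamma')}{\mathcal H^1(\Gamma')}=\frac{K_1^2}{E'}. \tag{5.2}
$$

**Proof.** Let the tip be $0$ and the tangent be $1$. Scale the load so that $K_1^2=\pi/32$. The Airy function of $S_K$ is then $\Phi_0=\frac16(\operatorname{Re}\sqrt z)^3$. For $|z_0|\le d$ consider the parabolic region
$$\Pi(z_0,d)=\{z:|z-z_0|+\operatorname{Re}z\le d\}.$$
It is convex and contains $\Sigma$.

**I.** Let $h_n\to0$, and let $\Gamma'_n$ be compact sets such that $\Gamma_n'/h_n\subset\Pi(z_0,d)\cap\overline B_1$. We claim that
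$$
\limsup_n\ h_n^{-1}\big(\tilde E(\Gamma)-\tilde E(\Gamma\cup\Gamma_n')\big)\le d\,K_1^2/E'. \tag{5.3}
$$
Increase $d$ by an arbitrarily small amount, fix $R>2$, and rescale by $h_n$ as in §3.2. For large $n$, the part of the rescaled crack $\Gamma\cup\Gamma'_n$ in $\overline B_{2R}$ lies in the interior of $\Pi(z_0,d)$.

Let $\sigma_n$ be the rescaled stress of $u_\Gamma$. It is divergence free across the crack, so $\sigma_n=\operatorname{cof}D^2\Phi_n$ for some $\Phi_n\in H^2(B_{2R})$. Since the faces are traction free, we may take $\Phi_n=0$ and $\nabla\Phi_n=0$ on the rescaled $\Gamma$. With this normalization, $\Phi_n\to\Phi_0$ in $H^2(B_{2R})$.

Let $\Phi$ be the function of Lemma A.1, which vanishes on $\Pi(z_0,d)$, and set
$$
\tau_n=\big(\sigma_n-\operatorname{cof}D^2(\chi_R\Phi_n)\big)+\operatorname{cof}D^2(\chi_R\Phi).
$$
The first summand is orthogonal to the gradients of admissible variations for $\Gamma$, and it vanishes in $B_R$. The second is divergence free, with compact support disjoint from the enlarged crack. Hence $\int\tau_n:\nabla v=0$ for every admissible variation $v$ for the enlarged crack.

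Adding such a $v$ to the equilibrium displacement lowers the rescaled energy by
$$
\int(\tau_n-\sigma_n):\nabla v-\tfrac12\int\mathsf C\nabla v:\nabla v\ \le\ \tfrac12\int\mathsf C^{-1}(\tau_n-\sigma_n):(\tau_n-\sigma_n).
$$
For symmetric $\tau$ we have $\mathsf C^{-1}\tau:\tau=(\operatorname{tr}\tau)^2/E'-\det\tau/\mu$. The Hessian determinant of a compactly supported function has integral zero. So the right-hand side equals
$$\frac1{2E'}\int\big|\Delta\big(\chi_R(\Phi-\Phi_n)\big)\big|^2.$$
Let $n\to\infty$ and then $R\to\infty$. By Lemma A.1 the limit is $\pi d/(32E')$, which proves (5.3).

**II.** Take $d=\cos^2(\phi/2)$ and $z_0=d\zeta$. Then $0$ and $\zeta$ lie on the boundary of $\Pi(z_0,d)$, so $[0,\zeta]\subset\Pi(z_0,d)$. This gives (5.1).

**III.** Let $\Gamma'\ni0$ be compact and connected, with length $1$. It is arcwise connected. Any finite subset is therefore contained among the vertices of a finite tree of arcs in $\Gamma'$, rooted at $0$.

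Orient the arcs away from $0$, and let $z_0$ be the sum of their chords. A vertex $z$ is the sum of the chords that lead to it, and $z_0-z$ is the sum of the other chords. Thus $|z|+|z-z_0|\le1$. By compactness, a single $z_0\in\overline B_1$ works for all $z\in\Gamma'$, and so $\Gamma'\subset\Pi(z_0,1)$.

For a sequence of increments, rescale by their lengths and pass to a subsequence along which $z_0$ converges. Then (5.3) applies with any $d>1$. This is the upper bound in (5.2). By Lemma 5.1, the tangent segment attains it. ∎

### 5.2 Griffith evolutions

**Proof of Theorem 2.5.** **I.** Let $\gamma$ be the maximal locally symmetric path without kink. By Lemma 5.1 and Proposition 5.2,
$$G(\Gamma_s;\gamma'(s))=G_{\max}(\Gamma_s)=K_1(s)^2/E'.$$
Set $c_0=\sqrt{E'G_c}/K_1$ and $\bar c(s)=\max_{[0,s]}c_0$. Along $\gamma$, conditions (2.2)–(2.3) become
$$
\dot c>0\ \Longrightarrow\ c\le c_0(\ell),\qquad\dot\ell>0\ \Longrightarrow\ c\ge c_0(\ell). \tag{5.4}
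$$
Define $c=t$ and $\ell=0$ for $t\le c_0(0)$. For later times, define $\ell$ by $\ell+\bar c(\ell)=t$ and put $c=\bar c(\ell)$. The second implication in (5.4) is clear. The first holds because $\bar c$ is locally constant where $\bar c>c_0$. The energy identity follows from Lemma 5.1 and the chain rule.

**II.** Now let $(\gamma,c,\ell)$ be any Griffith evolution, with kink angle $\phi$. The functions $c$ and $\ell$ are Lipschitz. Hence almost every value of either function is taken at a time where its derivative is positive and (2.2)–(2.3) hold.

Let $t_0=\sup\{t:\ell(t)=0\}$, so that $c(t)=t$ on $[0,t_0]$. Letting $t\downarrow t_0$ in (2.3) and using Corollary 3.6 gives $t_0^2\,G(\Gamma_0;e^{i\phi})\ge G_c$. Letting $t\uparrow t_0$ in (2.2) gives $t_0^2k_1^2/E'\le G_c$. By (5.1), $\phi=0$.

For a.e. $s$ the tangent direction maximizes $G(\Gamma_s;\cdot)$. By Lemma 5.1 and (F4), the energy release rate at a small angle $\vartheta$ from the tangent is
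$$\big(|K|^2-2\vartheta K_1K_2+O(\vartheta^2)\big)/E'.$$
So $K_1K_2=0$ a.e., and everywhere by continuity. By (2.3), $|K|$ is bounded away from zero on compact subsets of $[0,L)$. The continuous curve $s\mapsto K(s)$ therefore stays on the half-axis where it starts. Thus $\gamma$ is locally symmetric, and by Theorem 2.2 it is a restriction of the path of Step I.

It remains to identify $c$ and $\ell$. Apply (5.4) at the times preceding $t$. The first implication gives $c(t)\le\bar c(\ell(t))$. If $\ell(t)>0$, the second gives $c(t)\ge c_0(s)$ for a.e. $s<\ell(t)$. Hence $c=\bar c(\ell)$ when $\ell>0$, and the relation $c+\ell=t$ determines both functions. ∎

## 6. Incremental schemes

Let $\gamma$, $L'$ and $\beta$ be as in Theorem 2.8. By Theorem 2.2, $\theta\in C^{0,\beta}([0,L'])$. We take $\nu=\beta/2$. For a function $\eta$ we write $d(r)=\sup_{[0,r]}|\eta|$, and $d(r)=0$ for $r<0$.

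**Lemma 6.1.** *There are $\rho,\delta,C>0$ with the following property. Let $0<s\le L'$, and let $\eta$ be a real measurable function on $[0,s]$ with*
$$|\eta|\le\delta,\qquad |\eta(r)-\eta(s)|\le\delta(s-r)^\nu.$$
*Add to $\Gamma_0$ the arc $\tilde\gamma$ of length $s$ with tangent angle $\theta+\eta$. Its stress intensity factors $\tilde K$ satisfy $\tilde K_1>0$ and*
$$
|\tilde K-K(s)|\le Cd(s),\qquad\Big|\frac{2\tilde K_2}{\tilde K_1}-\eta(s)\Big|\le\tfrac14d(s)+Cd(s-\rho).
$$

**Proof.** Let $s_1=\max\{s-\rho,0\}$ and $\kappa=K_1(s_1)$, which is bounded below. We apply §3 and §4.1 to $\Gamma_{s_1}$, with exponent $\beta$ and $\phi=0$. The constants are uniform by Remark 3.5.

First attach to $\Gamma_{s_1}$ the arc with angle $\theta+\eta$ on $[s_1,s]$, and call $K'$ the resulting factors. After rescaling to $[0,1]$, the angles $\theta-\theta(s_1)$ and $\theta+\eta-\theta(s_1)$ have norm at most $C(\rho^\beta+\delta)$ in $\mathcal Q$. Since $m=0$ and $K_2(s)=0$, Proposition 3.4 and (4.3) give $|K'-K(s)|\le Cd(s)$ and
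$$
|K'_1-\kappa|\le C(\rho^\beta+\delta),\qquad\big|K'_2-\tfrac\kappa2\eta(s)\big|\le C(\rho^\beta+\delta)\,d(s).
$$
If $s_1=0$, then $\tilde K=K'$. If $s_1>0$, we claim that
$$|\tilde K-K'|\le C_\rho\,d(s_1).$$
The lemma then follows by choosing first $\rho$ and then $\delta$ small.

To prove the claim, let $U'$ be the sector $\rho U$ placed at the tip of $\Gamma_{s_1}$. Define a field $X$ as follows:

- $X=0$ on $\Gamma_0$ and outside $\Omega$;
- $X(\gamma(r))=\tilde\gamma(r)-\gamma(r)$ for $r\le s_1$;
- $X=X(\gamma(s_1))$ on $U'$.

The arc $\gamma([0,L'])$ is simple and $C^1$, stays away from $\partial\Omega$, and meets $\Gamma_0$ only at $0$, where it continues it. Hence $X$ has Lipschitz constant at most $Cd(s_1)$. Extend it to the plane with a comparable constant.

The map $\mathrm{id}+X$ sends $\Gamma_{s_1}$ to $\Gamma_0\cup\tilde\gamma([0,s_1])$, fixes $\partial\Omega$, and is a translation on $U'$. Pulling back by it changes the elasticity tensor only outside $U'$, and by $O(d(s_1))$. So $(\mathcal P_\rho,\mathbf e_\rho)$ changes by at most $C_\rho d(s_1)$ in $L^2$, and also in $\mathcal M_a$ by Lemma 3.1(i). The claim follows from the last assertion of Proposition 3.4. ∎

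**Proof of Theorem 2.8.** Let $\eta=\theta^h-\theta$. We show by induction that $d(jh)\le h^{3\beta/4}$ for $jh\le L'$, when $h$ is small. The case $j=0$ is trivial.

Assume the bound up to step $j$. Then
$$
|\eta(r)-\eta(jh)|\le Ch^{\beta/4}(jh-r)^\nu\qquad\text{for }r\le jh .
$$
Indeed, for $jh-r\ge h$ this follows from the bound on $d$. Within the last step $\theta^h$ is constant, and the inequality follows from $\theta\in C^{0,\beta}$.

Lemma 6.1 therefore applies. With $y_j=K_2^j/K_1^j$, it gives
$$
|\eta(jh)-2y_j|\le\tfrac14d(jh)+Cd(jh-\rho),\qquad|y_j|\le Cd(jh).
$$
These inequalities also hold for $j=0$, since $y_0=0$. In particular the next step is defined. For $jh<r\le\min\{(j+1)h,L'\}$,
$$
\eta(r)=\eta(jh)+\Theta(y_j)+O(h^\beta)=\eta(jh)-2y_j+o(y_j)+O(h^\beta).
$$
For small $h$, the term $o(y_j)$ is at most $\frac14d(jh)$ in modulus. Combining this with the same estimate at the earlier steps,
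$$
d(r)\le\tfrac12d(r)+Cd(r-\rho)+Ch^\beta\qquad\text{for }r\le\min\{(j+1)h,L'\}.
$$
Iterating at most $1+L'/\rho$ times gives $d(r)\le C'h^\beta$, with $C'$ independent of $j$ and $h$. For small $h$ this closes the induction and proves the bound on $\theta^h-\theta$. The bound on $K^j-K(jh)$ is the first estimate of Lemma 6.1. ∎

## Appendix A. Parabolic notches

For $|z_0|\le d$ let $\varrho=\operatorname{Re}\sqrt{z-z_0}$, and define $\varrho_0\ge0$ by $2\varrho_0^2=d-\operatorname{Re}z_0$. Then $\Pi(z_0,d)=\{\varrho\le\varrho_0\}$. Set
$$
\Phi=\tfrac16(\varrho-\varrho_0)_+^2(\varrho+2\varrho_0),\qquad\Phi_0=\tfrac16(\operatorname{Re}\sqrt z)^3 .
$$

**Lemma A.1.** *We have*
$$\lim_{R\to\infty}\int\big|\Delta\big(\chi_R(\Phi-\Phi_0)\big)\big|^2=\int|\Delta(\Phi-\Phi_0)|^2=\frac{\pi d}{16}.$$

**Proof.** At infinity, $\Phi-\Phi_0=O(|z|^{1/2})$ and its gradient is $O(|z|^{-1/2})$. The terms containing derivatives of $\chi_R$ therefore tend to zero in $L^2$. It remains to compute $I=\int|\Delta(\Phi-\Phi_0)|^2$.

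Let $p_0=\operatorname{Re}z^{-1/2}$ and $p_1=p_0(\cdot-z_0)$. Then $4\Delta\Phi_0=p_0$ and $4\Delta\Phi=p_1\mathbf 1_{\{\varrho>\varrho_0\}}$. Hence
$$
4|\Delta(\Phi-\Phi_0)|^2=(p_1-p_0)\Delta\Phi-p_0\Delta(\Phi-\Phi_0).
$$
The function $\Phi$ and its gradient vanish on $\Pi(z_0,d)$, and both $p_0$ and $p_1$ are harmonic outside this set. Likewise $\Phi_0$ and its gradient vanish on $\Sigma$. By Green's formula,
$$\int p_0\,\Delta(\chi_R\Phi)=\int p_1\,\Delta(\chi_R\Phi)=\int p_0\,\Delta(\chi_R\Phi_0)=0.$$
With $\mathcal C_Rw=w\,\Delta\chi_R+2\nabla w\cdot\nabla\chi_R$, it follows that
$$
4I=\lim_{R\to\infty}\int\Big(p_0\,\mathcal C_R(\Phi-\Phi_0)-(p_1-p_0)\,\mathcal C_R\Phi\Big) .
$$
Rescale this integral to $B_2\setminus B_1$. There $R^{-3/2}\Phi(Rz)\to\Phi_0$ in $C^1$, and
$$
R^{-1/2}(\Phi-\Phi_0)(Rz)\to-z_0\cdot\nabla\Phi_0-\tfrac12\varrho_0^2\operatorname{Re}\sqrt z,\qquad R^{3/2}(p_1-p_0)(Rz)\to-z_0\cdot\nabla p_0 .
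$$
Both convergences are bounded and hold a.e., and the first holds also for the gradients. Thus $I$ is a fixed linear function of $(z_0,\varrho_0^2)$. By reflection, it does not depend on $\operatorname{Im}z_0$. Two cases determine the remaining coefficients.

If $z_0=0$, the substitution $\sqrt z=x+iy$ gives
$$I=\int_0^{\varrho_0}\!\int_{\mathbb R}\frac{x^2}{4(x^2+y^2)}\,dy\,dx=\frac{\pi\varrho_0^2}8.$$

If $z_0=1$ and $\varrho_0=0$, then $16I=\int(\operatorname{Re}f)^2$, where $f=z^{-1/2}-(z-1)^{-1/2}$. By Cauchy's theorem, $f^2$ has integral zero on every horizontal line off the real axis. So $16I=\frac12\int|f|^2$. The primitive $2(\sqrt z-\sqrt{z-1})$ maps $\mathbb C\setminus(-\infty,1]$ conformally onto a half-disc of radius $2$, whence $16I=\pi$.

Therefore $I=\frac\pi{16}(\operatorname{Re}z_0+2\varrho_0^2)=\frac{\pi d}{16}$. ∎
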